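\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\setenumerate[1]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\MM}{\mathbf{M}}

\title[Odd zeta values outside number fields]{Odd zeta values outside number fields of linearly growing degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $N\geq C(m+1)(m+d\log(m+2))$, where $C$ is an absolute constant. We prove that no $N-m$ of the numbers $\zeta(3),\zeta(5),\dots,\zeta(2N+1)$ lie in a common number field of degree at most $d$, and we give an effective measure for their simultaneous approximation by elements of such a field. In particular, the first $N$ odd zeta values generate a field of degree at least $cN$. The proof combines Sprang's twists with an interpolation determinant whose columns are products of two derivatives of one auxiliary function.
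\end{abstract}

\maketitle

By the work of Euler and Lindemann, the Riemann zeta function takes transcendental values at the positive even integers. At the odd integers, progress has been slow. Ap\'ery \cite{apery} proved the irrationality of $\zeta(3)$, and Fauzan \cite{fauzan} has recently proved that of $\zeta(5)$. Rivoal \cite{rivoal} and Ball--Rivoal \cite{ball_rivoal} showed that the odd zeta values span an infinite-dimensional vector space over $\QQ$. Developing an idea of Zudilin \cite{zudilin}, Sprang \cite{sprang} found an elementary proof of the following statement: for each $m\geq0$ there is an $N>m$ such that any $N-m$ of the numbers
\begin{equation}\label{eq_values}
	\zeta(3),\zeta(5),\dots,\zeta(2N+1)
\end{equation}
include an irrational one. His elimination technique was refined by Fischler--Sprang--Zudilin \cite{fsz} and Lai--Yu \cite{lai_yu}. By combining it with Hankel determinants, Fischler--Lai--Sprang--Zudilin \cite{flsz} showed that the number of irrationals in \eqref{eq_values} is at least a constant times
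\[
	\sqrt{\frac{N\log\log N}{\log N}}.
\]
Fischler \cite{fischler} proved that the dimension of the $\QQ$-span of \eqref{eq_values} is at least a constant times $\sqrt{N/\log N}$.

In this note, we replace $\QQ$ in Sprang's theorem by an arbitrary number field $K\subset\CC$ of degree at most $d$. Fischler's theorem permits this for $N$ of order $(m+d)^2\log(m+d+1)$, and we are not aware of a better dependence on $d$ in the literature. We show that a \emph{linear} dependence suffices, namely
\[
	N\geq C(m+1)\bigl(m+d\log(m+2)\bigr).
\]
The result is also quantitative. For $J\subset\{1,\dots,N\}$ with $N-m$ elements and $\beta=(\beta_k)\in K^J$, Theorem \ref{thm_main} gives
\begin{equation}\label{eq_measure}
	\max_{k\in J}|\zeta(2k+1)-\beta_k|\geq c(N,\varepsilon)\, H_K(\beta)^{-2-\varepsilon},
\end{equation}
provided that $C$ is large in terms of $\varepsilon>0$. Here
\[
	H_K(\beta):=\prod_v\max\Bigl(1,\max_{k\in J}|\beta_k|_v\Bigr)^{[K_v:\QQ_v]}
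\]
is the height relative to $K$. The product is over the places of $K$, and $|\cdot|_v$ extends one of the usual absolute values of $\QQ$. For $m=0$, it follows that the numbers \eqref{eq_values} generate a field whose (possibly infinite) degree is at least a constant times $N$. Up to the constant, this is the bound that their linear independence would give. For $d=1$, it follows that at least a constant times $\sqrt N$ of them are irrational, which improves on \cite{flsz}.

Our starting point is the generating series
\[
	g(x)=\sum_{k\geq1}(2^{2k+1}-1)\zeta(2k+1)x^{2k}.
\]
As in \cite{sprang,fsz}, we remove the unwanted zeta values by combining the twists $g(bx)$ for several integers $b$. Our weights, however, are polynomials in $x$. The resulting function $f$ has Taylor coefficients of small height at many integers, and we form an interpolation determinant in the sense of Laurent \cite{laurent}. The use of Siegel's lemma, of many derivatives and of denominators which grow only polynomially in $N$ goes back to \cite{fischler}. These denominators cost a factor $\log N$. To win it back, we replace the roughly $N$ derivatives of $f$ by the pairwise \emph{products} of roughly $\sqrt N$ derivatives. The products have poles of much smaller order, so we can work on a much larger disc. A gain from the sparseness of poles is also behind the factor $\log\log N$ in \cite{flsz}.

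Finally, the bibliography of \cite{gamma} lists a preprint by OpenAI, dated December 11, 2026, and entitled \emph{Algebraic independence of odd zeta values}. We have not seen it, and nothing below depends on it. The statement in its title would contain Corollary \ref{cor_field} and all the qualitative results on odd zeta values quoted above. It would not by itself give a lower bound such as \eqref{eq_measure}.

\section{Integrality results}
We fix integers $N>m\geq0$, a set $J\subset\{1,\dots,N\}$ with $N-m$ elements, and $q\in\{1,2\}$, which will be the number of factors in our products. We put $B:=4(m+1)$ and assume that
\begin{equation}\label{eq_standing}
	N\geq 32B\binom{B+q}{q}.
\end{equation}
In particular, $N\geq640$. Throughout, $n$ is an integer exceeding an effectively computable bound which depends only on $N$ (and, from Section \ref{sec_asymptotic} on, on a parameter $\kappa$). We write
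\[
	D:=16Bn,\qquad L_k:=\lcm\{1,\dots,k\},\qquad \Delta:=\prod_{a=1}^{2N}L_{\lfloor D/a\rfloor}.
\]
Note that $D\leq Nn$ and that $L_D$ divides $\Delta$. The Chebyshev-type bound $L_k\leq3^k$ of \cite{hanson} gives $\Delta\leq3^{D(1+\log 2N)}\leq N^{2D}$. We will also use
\begin{equation}\label{eq_binomial}
	\left|\binom yk\right|\leq\binom{ND+D}{D}\leq N^{2D}\qquad\text{for } 0\leq k\leq D \text{ and } y\in\CC,\ |y|\leq ND.
\end{equation}
A polynomial is called \emph{integer-valued} if it maps $\ZZ$ to $\ZZ$. The first lemma is a variant of a well-known fact, compare \cite[\S3]{fischler}.

\begin{lem}\label{lem_denominator}
Let $G$ be an integer-valued polynomial of degree at most $D$. Then $\Delta\cdot G^{(l)}(j)\in\ZZ$ for all $j\in\ZZ$ and $0\leq l\leq2N$.
\end{lem}
\begin{proof}
The polynomial $G(j+t)$ is an integral linear combination of the $\binom ti$ with $i\leq D$. The $l$-th derivative of $\binom ti$ at $t=0$ is the coefficient of $z^i$ in $(\log(1+z))^l$. It is therefore a sum of terms $\pm1/(i_1\cdots i_l)$ with positive integers satisfying $i_1+\dots+i_l=i$. The $a$-th largest of these integers is at most $D/a$, so their product divides $\Delta$.
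\end{proof}

The series $g$ from the introduction is the Taylor series at $0$ of the function
\begin{equation}\label{eq_g}
	g(x):=\sum_{\substack{a\geq1\\ a\text{ odd}}}\left(\frac1{a-2x}+\frac1{a+2x}-\frac2a\right)=\sum_{\substack{a\geq1\\ a\text{ odd}}}\frac{8x^2}{a(a-2x)(a+2x)}.
\end{equation}
It is meromorphic on $\CC$, its poles are simple and lie in $\frac12+\ZZ$, and it satisfies $g(x+1)=g(x)-2/(2x+1)$. Hence, for $1\leq b\leq B$ and $j\in\ZZ$,
\begin{equation}\label{eq_rbj}
	r_{b,j}(x):=g(bx)-g(b(x-j))=-\sgn(j)\sum_a\frac{2}{2bx-a},
\end{equation}
where $a$ runs through the odd integers between $0$ and $2bj$. For $|j|\leq 4n$, we cancel these poles with the polynomials
\[
	\Pi_b(x):=4^{8bn}\binom{b(x+4n)-\frac12}{8bn}.
\]
The degree of $\Pi_b$ is $8bn\leq D/2$. Its zeros are the numbers $a/(2b)$ with $a$ odd and $|a|<8bn$. These are exactly the poles of $g(bx)$ in the disc $|x|\leq4n$.

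\begin{lem}\label{lem_Pi}
The polynomial $\Pi_b(x)$ is integer-valued. So is $L_D\Pi_b(x)/(2bx-a)$ for every odd $a$ with $|a|<8bn$.
\end{lem}
\begin{proof}
Since $(1+4z)^{\pm1/2}\in\ZZ[[z]]$, we have $4^i\binom yi\in\ZZ$ for all $y\in\frac12\ZZ$ and $i\geq0$. This proves the first claim. For the second, put $k=8bn$ and $y=b(x+4n)-\frac12$. Then $2bx-a=2(y-i)$ for some $0\leq i<k$, and
\[
	\frac{\Pi_b(x)}{2bx-a}=2\cdot\frac{i!\,(k-1-i)!}{k!}\cdot4^i\binom yi\cdot4^{k-1-i}\binom{y-i-1}{k-1-i}.
\]
The quotient of factorials equals $\int_0^1u^i(1-u)^{k-1-i}\,du$, which lies in $L_k^{-1}\ZZ$.
\end{proof}

The next lemma provides the weights for the elimination. Each weight only has to cancel the poles of its own twist. This keeps its degree linear in $m$.

\begin{lem}\label{lem_weights}
There are polynomials $G_1,\dots,G_B$ of degree less than $D$, not all zero, with the following properties:
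\begin{enumerate}
\item $G_b$ is the product of $\Pi_b$ and an integer-valued polynomial.
\item The polynomial $A_k:=\sum_{b=1}^Bb^{2k}G_b$ is zero for every $k\in\{1,\dots,N\}\setminus J$.
\item $|G_b(z)|\leq N^{12D}$ for all $z\in\CC$ with $|z|\leq2Nn$.
\end{enumerate}
\end{lem}
\begin{proof}
We look for polynomials of the form
\[
	G_b(x)=\Pi_b(x)\sum_{0\leq i<D/2}u_{b,i}\binom xi,\qquad u_{b,i}\in\ZZ.
\]
By \eqref{eq_binomial}, we have $|\Pi_b(z)\binom zi|\leq N^{5D}$ for $|z|\leq2Nn$. Condition (b) is equivalent to the $mD$ equations $A_k(1)=\dots=A_k(D)=0$. Their coefficients are integers of absolute value at most $B^{2N}N^{5D}$. The number of unknowns is $BD/2=2(m+1)D$, which is more than twice the number of equations. By Siegel's lemma, there is a non-zero integral solution with
\[
	|u_{b,i}|\leq BD\cdot B^{2N}N^{5D}\leq N^{6D}.
\]
It satisfies (c), because $DN^{11D}\leq N^{12D}$.
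\end{proof}

Our auxiliary function is
\[
	f(x):=\sum_{b=1}^BG_b(x)g(bx).
\]
It is holomorphic on a neighbourhood of the disc $|x|\leq4n$. We will replace the zeta values in its Taylor expansions by other numbers, so we need a formal version of $f$. Consider the polynomial ring
\[
	\mathcal R:=\CC(x)[\,Y_{b,p}:1\leq b\leq B,\ p\geq0\,],
\]
in which $Y_{b,p}$ stands for the $p$-th derivative of $g(bx)$. Put
\[
	r_b(x):=g(b(x+1))-g(bx)=-\sum_{\substack{0<a<2b\\ a\text{ odd}}}\frac2{2bx+a}.
\]
We define a derivation $\partial$ and an automorphism $\sigma$ of the $\CC$-algebra $\mathcal R$ by
\[
	\partial x=1,\quad \partial Y_{b,p}=Y_{b,p+1},\qquad \sigma x=x+1,\quad \sigma Y_{b,p}=Y_{b,p}+r_b^{(p)}(x).
\]
They commute. For $F:=\sum_bG_bY_{b,0}$ and $i\geq0$ we have
\begin{equation}\label{eq_shift}
	\sigma^iF=\sum_{b=1}^BG_b(x+i)Y_{b,0}+P_i(x+i),\qquad\text{where}\quad P_j:=\sum_{b=1}^BG_b\,r_{b,j}.
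\end{equation}
If $|j|\leq4n$, then $L_DP_j$ is an integer-valued polynomial of degree less than $D$, by \eqref{eq_rbj} and Lemma \ref{lem_Pi}.

Let $\beta=(\beta_k)\in\CC^J$, and put $\beta_k:=\zeta(2k+1)$ for all positive integers $k\notin J$. For $j\in\ZZ$ we define a homomorphism of $\CC$-algebras $\ev_j\colon\mathcal R\to\CC((t))$, depending on $\beta$, by
\[
	x\mapsto j+t,\qquad Y_{b,p}\mapsto\frac{d^p}{dt^p}\Bigl(r_{b,j}(j+t)+\sum_{k\geq1}(2^{2k+1}-1)\beta_k(bt)^{2k}\Bigr).
\]
Since $r_{b,j+1}(j+1+t)=r_{b,j}(j+t)+r_b(j+t)$, we have
\begin{equation}\label{eq_ev}
	\ev_j\circ\,\sigma=\ev_{j+1},\qquad \ev_j\circ\,\partial=\frac d{dt}\circ\ev_j.
\end{equation}
We write $\xi:=(\zeta(2k+1))_{k\in J}$. For $\beta=\xi$, the series $\ev_j(\Phi)$ is the expansion at $x=j$ of the meromorphic function obtained from $\Phi\in\mathcal R$ by substituting the $p$-th derivative of $g(bx)$ for $Y_{b,p}$.

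We can now define our matrix. Let $\rho$ be the largest integer such that $1,F,\sigma F,\dots,\sigma^{\rho-1}F$ are linearly independent over $\CC(x)$. By \eqref{eq_shift}, we have $1\leq\rho\leq B$. Let $h$ be the largest positive integer with
\[
	\mu:=\binom{\rho h+q}{q}\leq\frac N{32B}.
\]
It exists by \eqref{eq_standing}. Replacing $h$ by $h+1$ multiplies $\mu$ by at most $4$. Thus $M:=\mu D$ satisfies
\begin{equation}\label{eq_M}
	\frac{Nn}8<M\leq\frac{Nn}2.
\end{equation}
There are $\mu$ monomials $Z$ of degree at most $q$ in the $\rho h$ elements
\[
	Z_{i,p}:=\partial^p\sigma^iF,\qquad 0\leq i<\rho,\quad 0\leq p<h.
\]
Let $\Phi_1,\dots,\Phi_M\in\mathcal R$ be the products $\binom xa\cdot Z$ with $0\leq a<D$. We define
\[
	\MM(\beta):=\left(\Delta^5\cdot\frac{d^l}{dt^l}\ev_j(\Phi_\nu)\Big|_{t=0}\right)_{(j,l),\,\nu}.
\]
The rows are indexed by the pairs of integers with $|j|\leq n$ and $0\leq l<N$, and the columns by $1\leq\nu\leq M$. Recall that the \emph{length} of a polynomial is the sum of the absolute values of its coefficients.

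\begin{lem}\label{lem_entries}
As a function of $\beta\in\CC^J$, each entry of $\MM(\beta)$ is a polynomial with integer coefficients, of degree at most $q$ and of length at most $\Theta:=N^{40D}$.
\end{lem}
\begin{proof}
For $|j|\leq4n$, consider the power series
\[
	\ev_j(F)=P_j(j+t)+\sum_{k\geq1}(2^{2k+1}-1)\beta_k\,t^{2k}A_k(j+t)
\]
and one of its derivatives of order at most $2N$ at $t=0$. The terms with $k>N$ do not contribute. By Lemma \ref{lem_weights}(b), the derivative is therefore a polynomial of degree at most $1$ in $(\beta_k)_{k\in J}$. Its coefficients lie in $\Delta^{-2}\ZZ$, by Lemma \ref{lem_denominator} applied to $A_k$ and $L_DP_j$. By the maximum principle, the bound in Lemma \ref{lem_weights}(c) also holds for the polynomials $G_b(z)/(2bz-a)$ which occur in $P_j$. So Cauchy's estimate shows that the length is at most $N^{13D}$.

We have $\ev_j(Z_{i,p})=\frac{d^p}{dt^p}\ev_{j+i}(F)$. For the indices in question, $|j+i|\leq n+B\leq4n$ and $p+l<h+N\leq2N$, so the above applies to the $l$-th derivative of $\ev_j(Z_{i,p})$. The derivatives of $\binom xa$ at $j$ of order less than $N$ lie in $\Delta^{-1}\ZZ$ and are bounded by $N!\,N^{2D}$. The Leibniz rule now shows that the entries of $\MM(\beta)$ have integer coefficients, degree at most $q$, and length at most
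\[
	\Delta^5\cdot3^N\cdot N!\,N^{2D}\cdot N^{26D}\leq N^{40D}.\qedhere
\]
\end{proof}

\section{Non-vanishing}
We show that $\MM(\beta)$ has full column rank for every $\beta$. The first step follows the classical argument for H\"older's theorem on the gamma function, compare \cite{hardouin_singer}.

\begin{lem}\label{lem_one}
Let $\mathcal V\neq0$ be a finite-dimensional $\CC(x)$-subspace of $\mathcal R$ with $\sigma\mathcal V\subset\mathcal V$. Then $1\in\mathcal V$.
\end{lem}
\begin{proof}
Only finitely many variables $Y_{b,p}$ occur in $\mathcal V$. Order the monomials in these variables by degree, and then lexicographically. Choose a non-zero $P\in\mathcal V$ with the smallest possible leading monomial and with leading coefficient $1$. The element $\sigma P-P\in\mathcal V$ contains only smaller monomials, so $\sigma P=P$.

Suppose that $P$ has positive degree. The partial derivatives $\partial/\partial Y_{b,p}$ commute with $\sigma$. Differentiating $P$ suitably often, we obtain a $\sigma$-invariant element $c+\sum c_{b,p}Y_{b,p}$ of $\mathcal R$ of degree exactly $1$. The rational functions $c_{b,p}$ are periodic, hence constant, and
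\begin{equation}\label{eq_coboundary}
	\sum_{b,p}c_{b,p}\,r_b^{(p)}(x)=c(x)-c(x+1).
\end{equation}
Let $b$ be maximal such that $c_{b,p}\neq0$ for some $p$. The left-hand side of \eqref{eq_coboundary} has exactly one pole in the class $-\frac1{2b}+\ZZ$, namely $-\frac1{2b}$. Hence $c$ has a pole in this class. If $x_0$ and $x_1$ are its smallest and its largest pole there, then the right-hand side has poles at both $x_0-1$ and $x_1$. This contradiction shows that $P=1$.
\end{proof}

\begin{lem}\label{lem_rank}
For every $\beta\in\CC^J$, the matrix $\MM(\beta)$ has rank $M$.
\end{lem}
\begin{proof}
By the definition of $\rho$, the vectors $(G_b(x+i))_{b}$ with $0\leq i<\rho$ are linearly independent over $\CC(x)$. The element $Z_{i,p}$ has degree $1$, and its part involving variables with second index at least $p$ is $\sum_bG_b(x+i)Y_{b,p}$. So the linear parts of the $Z_{i,p}$ are linearly independent, and the $Z_{i,p}$ are algebraically independent over $\CC(x)$. Consequently, $\Phi_1,\dots,\Phi_M$ are linearly independent over $\CC$.

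Next, $\sigma^\rho F$ is a $\CC(x)$-linear combination of $1,F,\dots,\sigma^{\rho-1}F$. Applying $\partial^p$ for $p<h$, we see that the $\CC(x)$-span of $1$ and the $Z_{i,p}$ is stable under $\sigma$. Hence so is the $\mu$-dimensional $\CC(x)$-span of the monomials $Z$.

Now suppose that the columns of $\MM(\beta)$ are linearly dependent. Then there is a non-zero $\CC$-linear combination $P$ of $\Phi_1,\dots,\Phi_M$ with
\[
	\ev_j(P)\in t^N\CC[[t]]\qquad\text{for }|j|\leq n.
\]
Let $\tau\leq\mu$ be maximal such that $P,\sigma P,\dots,\sigma^{\tau-1}P$ are linearly independent over $\CC(x)$. Their span is stable under $\sigma$, so it contains $1$ by Lemma \ref{lem_one}. Since $\rho+\mu\leq4n$, formula \eqref{eq_shift} shows that the coefficients of these $\tau$ elements, viewed as polynomials in the $Y_{b,p}$, are polynomials in $x$ of degree less than $3D$. Let $Q(x)$ be a non-zero $\tau\times\tau$ minor of their coefficient matrix. Cramer's rule gives polynomials $Q_i(x)$ with
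\[
	Q=\sum_{i=0}^{\tau-1}Q_i\cdot\sigma^iP,\qquad \deg Q\leq3\mu D\leq\frac32Nn.
\]
We apply $\ev_j$ and use \eqref{eq_ev}. It follows that $Q$ vanishes to order at least $N$ at each integer $j$ with $-n\leq j\leq n-\mu$. Thus $N(2n-\mu)\leq\frac32Nn$, which is false for $n>2N$.
\end{proof}

\section{Asymptotic behaviour}\label{sec_asymptotic}
At the point $\beta=\xi$, the columns of our matrix come from meromorphic functions. This forces the matrix to be exponentially close to one of small rank. Fix $0<\kappa<\frac14$. If $q=2$, we assume in addition that
\begin{equation}\label{eq_second}
	N\geq(m+1)^4\quad\text{and}\quad N\geq(256/\kappa)^{40}.
\end{equation}
We put
\[
	\lambda:=\frac{\kappa\gamma N}8,\qquad\text{where}\quad
	\gamma:=\begin{cases}\log2&\text{if }q=1,\\ \frac1{10}\log N&\text{if }q=2.\end{cases}
\]

\begin{lem}\label{lem_small}
The matrix $\MM(\xi)$ is the sum of a matrix of rank at most $3\kappa M$ and a matrix whose entries have absolute value at most $\Theta e^{-\lambda n}$.
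\end{lem}
\begin{proof}
We regard each $\Phi=\Phi_\nu$ as a meromorphic function. It is the product of some $\binom xa$ and at most $q$ of the functions $f^{(p)}(x+i)$ with $p<h$ and $i<\rho$. Define the integers
\[
	w:=\left\lceil\frac{\kappa Nn}8\right\rceil,\qquad
	T:=\begin{cases}3n&\text{if }q=1,\\ 2n\lceil N^{1/10}\rceil&\text{if }q=2.\end{cases}
\]
Then $(n+1)/T\leq e^{-\gamma}\leq\frac12$ and $T+B+1\leq2Nn$. By \eqref{eq_M}, we have $w\leq2\kappa M$.

We first bound $\Phi$ on the circle $|z|=T$. If $y\in\CC$ has distance at least $\frac14$ from $\frac12+\ZZ$, then for odd $a\geq1$ one of the numbers $|a\pm2y|$ is at least $a$ and the other is at least $\frac12$. So \eqref{eq_g} gives $|g(y)|\leq20|y|^2$. Now let $|z|=T$. Since $|bz|$ is an integer, $b(z+i)$ has distance at least $\frac12$ from $\frac12+\ZZ$. We apply Cauchy's estimate on the circle of radius $1/(4B)$ around $z+i$ and use Lemma \ref{lem_weights}(c). This gives $|f^{(p)}(z+i)|\leq N^{13D}$, and hence
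\[
	|\Phi(z)|\leq N^{28D}\qquad\text{for }|z|=T.
\]

Let $S(x)$ be the sum of the principal parts of $\Phi$ at its poles in the disc $|x|<T$. By the residue theorem, we have in this disc
\[
	\Phi(x)-S(x)=\frac1{2\pi\mathrm i}\oint_{|z|=T}\frac{\Phi(z)}{z-x}\,dz=U(x)+E(x),
\]
where $U$ is a polynomial of degree less than $w$ and
\[
	E(x):=\frac1{2\pi\mathrm i}\oint_{|z|=T}\Bigl(\frac xz\Bigr)^w\frac{\Phi(z)}{z-x}\,dz.
\]
For $|x|\leq n+1$ we have $|E(x)|\leq2N^{28D}e^{-\gamma w}$. So for $|j|\leq n$ and $l<N$,
\[
	\Delta^5|E^{(l)}(j)|\leq2\,N!\,N^{38D}e^{-\gamma w}\leq\Theta e^{-\lambda n}.
\]
These numbers form the second matrix in the statement. The first one is formed in the same way from the functions $S+U$. To bound its rank, it suffices to show that the functions $S$ belonging to the different columns lie in a common space of dimension at most $\kappa M$.

If $q=1$, then $S=0$, because $f$ is holomorphic for $|x|\leq4n$ and $i<B\leq n$. Let $q=2$. The poles of $\Phi$ in $|x|<T$ are among the at most $2B^2T$ points $a/(2b)$ with $b\leq B$, $a$ odd and $|a|<2bT$. Their orders are at most $2h$. From $h^2/2\leq\mu\leq N/(32B)$ we obtain $h\leq\frac14\sqrt{N/B}$. Moreover, $B\leq4N^{1/4}$ and $T\leq4nN^{1/10}$. So the dimension in question is at most
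\[
	4hB^2T\leq N^{1/2}B^{3/2}T\leq32N^{39/40}n\leq\frac{\kappa Nn}8\leq\kappa M,
\]
by \eqref{eq_second} and \eqref{eq_M}.
\end{proof}

\section{Conclusion}
It remains to compare the upper bound from Lemma \ref{lem_small} with Liouville's inequality.

\begin{thm}\label{thm_main}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. Let $m\geq0$, $d\geq1$ and $N$ be integers with
\[
	N\geq C_\varepsilon(m+1)\bigl(m+d\log(m+2)\bigr).
\]
Then, for every subset $J\subset\{1,\dots,N\}$ with $N-m$ elements, every number field $K\subset\CC$ of degree at most $d$ and every $\beta\in K^J$, we have
\[
	\max_{k\in J}|\zeta(2k+1)-\beta_k|\geq c(N,\varepsilon)\,H_K(\beta)^{-2-\varepsilon},
\]
where $c(N,\varepsilon)>0$ is effectively computable. If also $N\geq C_\varepsilon(m+1)d\log N$, then the exponent $-2-\varepsilon$ can be replaced by $-1-\varepsilon$.
\end{thm}
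\begin{proof}
Choose $0<\kappa<\frac14$ with $2/(1-4\kappa)\leq2+\varepsilon$, and let $C=C_\varepsilon$ be large in terms of $\kappa$. We take $q=1$ if $N\geq C(m+1)d\log N$ or $N<(m+1)^4$. Otherwise we take $q=2$.

If $q=1$, then $N\geq\frac12C(m+1)^2$, which gives \eqref{eq_standing}. We also have $N\geq\frac14C(m+1)d\log N$. If $q=2$, then $N\geq(m+1)^4$ and $N\geq\frac12C(m+1)d$, which give \eqref{eq_standing} and \eqref{eq_second}. In both cases
\[
	\gamma N\geq\frac C{20}(m+1)d\log N.
\]
Since $D=64(m+1)n$ and $C$ is large, it follows that
\begin{equation}\label{eq_budget}
	N^{41dD}\leq e^{\kappa\lambda n}.
\end{equation}

Let $n\geq n_0$, where $n_0=n_0(N,\varepsilon)\geq1$ is an integer so large that the preceding lemmas hold and $12M\leq N^D$. We claim that
\begin{equation}\label{eq_claim}
	\max_{k\in J}|\zeta(2k+1)-\beta_k|\leq e^{-\lambda n}\quad\text{implies}\quad H_K(\beta)^q\geq e^{(1-4\kappa)\lambda n}.
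\end{equation}
By Lemma \ref{lem_rank}, some $M\times M$ minor $\mathcal D(\beta)$ of $\MM(\beta)$ is non-zero. By Lemma \ref{lem_entries}, $\mathcal D$ is a polynomial with integer coefficients, of degree at most $qM$ and of length at most $M!\,\Theta^M$. The product formula in $K$ therefore gives
\begin{equation}\label{eq_liouville}
	1\leq|\mathcal D(\beta)|\cdot(M!\,\Theta^M)^{d-1}H_K(\beta)^{qM}.
\end{equation}

Assume the first inequality in \eqref{eq_claim}. Since $\zeta(2k+1)\leq2$ and $|\beta_k|\leq3$, the entries of $\MM(\xi)$ are bounded by $4\Theta$, and those of $\MM(\beta)-\MM(\xi)$ by $5\Theta e^{-\lambda n}$. By Lemma \ref{lem_small}, we can write $\MM(\beta)=\mathbf A+\mathbf E$. Here $\mathbf A$ has rank at most $3\kappa M$ and entries bounded by $5\Theta$, while $\mathbf E$ has entries bounded by $6\Theta e^{-\lambda n}$. We expand $\mathcal D(\beta)$ by multilinearity in the columns. All terms with more than $3\kappa M$ columns from $\mathbf A$ vanish, so
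\[
	|\mathcal D(\beta)|\leq2^M\,M!\,(6\Theta)^Me^{-(1-3\kappa)\lambda nM}.
\]
Inserting this in \eqref{eq_liouville} and taking $M$-th roots, we get
\[
	e^{(1-3\kappa)\lambda n}\leq12(M\Theta)^dH_K(\beta)^q\leq N^{41dD}H_K(\beta)^q.
\]
Together with \eqref{eq_budget}, this proves \eqref{eq_claim}.

Finally, let $n$ be the least integer $n\geq n_0$ with $e^{(1-4\kappa)\lambda n}>H_K(\beta)^q$. Then \eqref{eq_claim} yields
\[
	\max_{k\in J}|\zeta(2k+1)-\beta_k|>e^{-\lambda n}\geq e^{-\lambda n_0}H_K(\beta)^{-q/(1-4\kappa)}.
\]
As $q/(1-4\kappa)\leq q+\varepsilon$, both assertions follow.
\end{proof}

We take $\varepsilon=1$ and put
\[
	N_{m,d}:=\bigl\lceil C_1(m+1)\bigl(m+d\log(m+2)\bigr)\bigr\rceil.
\]

\begin{cor}\label{cor_field}
Let $K\subset\CC$ be a number field of degree at most $d$, and let $N\geq N_{m,d}$. Then every subset of
\[
	\{\zeta(3),\zeta(5),\dots,\zeta(2N+1)\}
\]
with $N-m$ elements contains a number outside $K$. In particular, there is an absolute constant $c>0$ such that, for all large $N$,
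\[
	[\QQ(\zeta(3),\zeta(5),\dots,\zeta(2N+1)):\QQ]\geq cN
\]
and at least $c\sqrt N$ of these $N$ numbers are irrational.
\end{cor}
\begin{proof}
If such a subset were contained in $K$, we could take $\beta=\xi$ in Theorem \ref{thm_main}. The last two statements are the cases $m=0$ and $d=1$.
\end{proof}

Euler's formula writes the first $N$ even zeta values as polynomials of degree at most $N$ in the single number $\pi^2$. For the odd zeta values, our measure excludes such a formula with degrees up to a small multiple of $N$, whichever real number takes the place of $\pi^2$.

\begin{cor}\label{cor_euler}
Let $\alpha$ be a real number, let $\delta\geq1$ be an integer, and let $N\geq N_{m,6\delta}$. Then at least $m+1$ of the numbers $\zeta(3),\zeta(5),\dots,\zeta(2N+1)$ are not of the form $P(\alpha)$ with $P\in\QQ[X]$ of degree at most $\delta$.
\end{cor}
\begin{proof}
Suppose that $\zeta(2k+1)=R_k(\alpha)$ for all $k$ in a set $J$ with $N-m$ elements, where $R_k\in\QQ[X]$ has degree at most $\delta$. Put $d=6\delta$. By Corollary \ref{cor_field}, $\alpha$ is not algebraic of degree at most $d$. For such a real number, a theorem of Wirsing \cite{wirsing} provides infinitely many algebraic numbers $\theta$ of degree at most $d$ with
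\[
	|\alpha-\theta|<H(\theta)^{-1-d/2},
\]
where $H(\theta)$ is the naive height of the minimal polynomial of $\theta$ over $\ZZ$. Take $K=\QQ(\theta)$ and $\beta_k=R_k(\theta)$. With constants independent of $\theta$, we have
\[
	H_K(\beta)=O\bigl(H(\theta)^\delta\bigr),\qquad |\zeta(2k+1)-\beta_k|=O\bigl(H(\theta)^{-1-3\delta}\bigr).
\]
For large $H(\theta)$, this contradicts Theorem \ref{thm_main} with $\varepsilon=1$.
\end{proof}

\begin{rem}
The optimal form of Corollary \ref{cor_field} would allow $N=m+1$ for every $d$. This is equivalent to the transcendence of all odd zeta values, and our argument falls well short of it. It does not even give a positive proportion of irrational values: the zero estimate in Lemma \ref{lem_rank} relies on \eqref{eq_standing}, which forces $N$ to be at least of order $m^2$.
\end{rem}

\end{document}
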